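# One stabilization suffices in large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Stabilization Conjecture asserted that two Heegaard splittings of a 3-manifold become isotopic after one stabilization of the splitting of larger genus. It is false in general. We prove that it holds in every closed orientable 3-manifold once the larger genus exceeds a universal constant times the number of tetrahedra in a triangulation. In particular, the number of stabilizations needed is bounded in terms of the manifold alone.

## 1. Introduction

Let $M$ be a closed, connected, orientable 3-manifold. A Heegaard splitting is an ordered pair $P=(A,B)$ of complementary handlebodies, taken up to isotopy. We write $SP$ for $P$ stabilized once. A *stabilization* of $P$ is any $S^kP$ with $k\ge0$. By the Reidemeister–Singer theorem, two splittings of genera $p\ge q$ have a common stabilization. The stabilization problem asks how large its genus must be, and the Stabilization Conjecture [S1] predicted that $p+1$ is always enough.

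The following results were known.

* Genus $p+1$ suffices for some special families, including many Seifert fibred spaces (Schultens [Su]) and the Casson–Gordon examples (Sedgwick [Se]).
* The conjecture is false in general (Hass–Thompson–Thurston [HTT], Bachman [B3], Johnson [J1]). Genus $p+q$ can be necessary.
* Rubinstein and Scharlemann [RS] gave a bound linear in $p$ and $q$ for non-Haken manifolds. The main application in Kobayashi–Rieck [KR1], the starting point of this paper, concerns pairs of Heegaard surfaces in the position used for that bound.
* The best general upper bound is $\frac32p+2q-1$, in a preprint of Johnson [J2].
* A non-Haken irreducible manifold has only finitely many unstabilized splittings (Li [L2]), so its splittings of large genus are unique. Haken manifolds can have unstabilized splittings of arbitrarily large genus, as the Casson–Gordon examples show.

Even in a fixed manifold, the general bound allows the number of stabilizations to grow with $p$. We show that this number is eventually at most one.

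**Theorem A.** *There is a universal integer $c$ with the following property. If $M$ has a triangulation with $t$ tetrahedra, then any two Heegaard splittings of $M$, of genera $p\ge q$, have a common stabilization of genus*
$$\max\{p+1,\;ct\}.$$

Neither $M$ nor the splittings are assumed irreducible. The main step is the following.

**Theorem B.** *With $c$ and $t$ as above, for every splitting $P$ of genus $p>ct$ there is a splitting $P'$ of genus $p-1$ with $SP=S^2P'$.*

**Corollary.**

1. *Any two splittings of $M$ of the same genus become isotopic after at most $ct$ stabilizations.*
2. *If $M$ is irreducible and atoroidal, for example hyperbolic, then only finitely many pairs of splittings of $M$ violate the Stabilization Conjecture.*

Part 2 follows from Theorem A because such a manifold has finitely many splittings of each genus [L1].

The Casson–Gordon examples show that $p+1$ cannot be replaced by $p$. By [HTT], the threshold cannot be independent of $M$. Its linear order is optimal in Theorem B, since $F_h\times S^1$, with $F_h$ a surface of genus $h$, has Heegaard genus $2h+1$ and a triangulation with $O(h)$ tetrahedra. We do not decide whether genus $p+q$ always suffices below the threshold.

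**Method.** An almost normal surface of large genus consists mostly of parallel sheets. Schleimer [Sl] and Kobayashi–Rieck [KR2] used this to bound Hempel distance. Our new tool is a spanning forest in the surface that is almost invariant under passing to the next sheet (§3). Its dual graph yields an $I$-bundle that can be moved from one handlebody to the other, lowering the genus (§§4–5). The forest itself gives a linear bound for the splittings of small genus that remain (§6).

Throughout, $O(t)$ denotes a quantity bounded in absolute value by a universal constant times $t$. After subdividing twice, we assume that the triangulation $T$ is simplicial. We write $T^k$ for its $k$-skeleton and $N(\cdot)$ for a regular neighbourhood.

## 2. Background

We use three standard results.

**(F1) Splittings of compression bodies** [W, CG, ST1]. A Heegaard splitting of a compression body $C$ that separates $\partial_+C$ from $\partial_-C$ is a stabilization of the trivial splitting. This includes handlebodies and products.

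Lei [Le] observed the following consequence. Suppose $(V,U)$ and $(V',U')$ are splittings of one manifold, and $V'$ is obtained from $V$ by attaching 1-handles. Then $(V',U')$ is a stabilization of $(V,U)$, because its surface gives a splitting of $U$ of the kind just described. The same holds with the two sides exchanged.

**(F2) Amalgamation** (see [La, §3]). Suppose a manifold is built from successive cobordisms, each with a Heegaard splitting. Choose corresponding handle decompositions and move all 0- and 1-handles before all 2- and 3-handles. The resulting Heegaard splitting is the *amalgamation*. It is independent of the choices and can be formed in stages. Stabilizing one of the given splittings stabilizes the amalgamation.

**(F3) Untelescoping and normal form.** Let $M\ne S^3$ be irreducible and let $P$ be unstabilized of genus $p$. By Scharlemann–Thompson [ST2] (see [La, Theorem 3.4]), $P$ is the amalgamation of a decomposition of $M$, along a closed surface $\Sigma$, into connected compression bodies $C_1,\dots,C_n$ with these properties.

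* No $C_j$ is a ball or a product $\partial_-C_j\times I$.
* The *lower* body $C_{2i-1}$ and the *upper* body $C_{2i}$ have the same positive boundary. This *thick* surface is a strongly irreducible Heegaard surface of their union.
* The remaining components of $\Sigma$ are *thin*. Each is incompressible, has positive genus, and lies in the negative boundaries of an upper body and a later lower body.

Moreover, $\Sigma$ can be isotoped to meet the tetrahedra in normal triangles and quadrilaterals, apart from at most one exceptional piece in each thick surface. An exceptional piece is an octagon, or two normal discs joined by a tube parallel to an edge. This is the Rubinstein–Stocking theorem [Ru, St] in its form for generalized splittings; see [B1], and also [B2] and [La, §4].

Every thick surface has genus at most $p$, and
$$\chi(\Sigma_{\rm thick})-\chi(\Sigma_{\rm thin})=2-2p. \tag{1}$$

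**Until §7, we assume that $M$, $P$ and $\Sigma$ are as in (F3).**

**Lemma 1.** *The surface $\Sigma$ has $O(t)$ components.*

*Proof.* By Kneser–Haken finiteness, the thin surfaces fall into $O(t)$ parallel classes. It suffices to show that no class has five members. If one does, four of the pieces $C_{2i-1}\cup C_{2i}$ are products $F\times I$ glued end to end.

Suppose the thick surface of one of these pieces separates its two boundary components. Its splitting is nontrivial, so (F1) and (F2) show that $P$ is stabilized. Hence each piece is either a *source*, with both boundary components in its upper body, or a *sink*, with both in its lower body. Its thick surface has genus at least $2g(F)$.

Sources and sinks alternate, so some sink $X$ lies between two distinct sources $X'$ and $X''$. We may reorder the pieces so that $X',X'',X$ come first. Amalgamating $X''$ and $X$ gives a splitting of $F\times I$ that separates the boundary components and has genus at least $3g(F)$. Again $P$ is stabilized, a contradiction. ∎

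The next lemma will let us amalgamate without disturbing given $I$-bundles.

**Lemma 2.** *Let $C$ be one of the $C_j$. Let $J_1,\dots,J_r,W$ be disjoint $I$-bundles in $C$, each meeting $\partial C$ exactly in its horizontal boundary. Assume that:*

* *the horizontal boundary of $J_i$ lies in $\partial_+C$, and its base is connected, has exactly one boundary circle, and is not a disc;*
* *$W=R\times I$ with $R\times0\subset\partial_-C$ and $R\times1\subset\partial_+C$, where $R$ is a regular neighbourhood of a graph with no tree components and $H_1(R)\to H_1(\partial_-C)$ is injective.*

*Then there are disjoint discs, with boundary in $\partial_+C$ and missing the bundles, that cut $C$ into handlebodies and a copy of $\partial_-C\times I$. They can be chosen so that $W$ is vertical in this product and each $J_i$ lies in a handlebody $\hat J_i$ obtained from $J_i$ by attaching a ball along a disc in its vertical boundary.*

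*Proof.* We cut off pieces one at a time; what remains is always a union of compression bodies. Consider the frontier annuli of the bundles. Each is incompressible in its own bundle. So if their union is compressible, there is a compressing disc outside all the bundles.

Such a disc cannot compress the annulus of $J_i$. Otherwise two discs would cut off an $I$-bundle over a closed surface other than $S^2$. This piece would miss $\partial_-C$ and so be a handlebody, which is absurd.

If the disc compresses an annulus of $W$, the corresponding curve of $\partial R$ bounds a disc $E\subset\partial_-C$. By the homology assumption, $E$ contains no component of $R$, and $\partial E$ is the whole boundary of a component $R_0$. A neighbourhood of $(R_0\times I)\cup E$ is then a product, cut off by a disc, in which $R_0\times I$ is vertical. Remove it. We may therefore assume that all the annuli are incompressible.

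Suppose some $J_i$ remains. An incompressible annulus with boundary in $\partial_+C$ is boundary compressible. An outermost-arc argument gives a boundary compressing disc $\Delta$ that meets the annuli in just one essential arc, lying in the annulus of some $J_i$. The core of that annulus is zero in $H_1(J_i;\mathbb Z/2)$ and meets $\Delta$ once, so $\Delta$ lies outside $J_i$. Put $\hat J_i=J_i\cup N(\Delta)$. Its frontier is a disc, along which we cut it off.

Finally only the annuli of $W$ remain. Disjoint incompressible annuli running from $\partial_-C$ to $\partial_+C$ miss some complete system of compressing discs, and are vertical in the product obtained by cutting along it. Choose that product structure to agree with the one on $W$. ∎

## 3. An almost invariant forest

Compress the tubes of $\Sigma$ to obtain a surface $\Sigma'$. It has $O(t)$ components. It is divided into *discs* with at most eight sides by the graph
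$$G=\Sigma\cap T^2,$$
whose edges are normal arcs. The arcs and the discs each fall into $O(t)$ families of parallel copies. We use the following terms.

* A *segment* is the part of an edge of $T$ between consecutive points of $\Sigma$.
* A *rectangle* is the part of a face between consecutive parallel arcs, called its *sides*.
* A *prism* is the part of a tetrahedron between consecutive parallel discs, called its *ends*, provided that neither disc meets a tube.

Each of these lies in one $C_j$, and is called lower or upper accordingly. Every component of $\Sigma$ has a lower body on one side and an upper body on the other. All but $O(t)$ vertices, arcs and discs have a segment, rectangle or prism, respectively, on each side.

Give these cells compatible $I$-fibrations, and thicken the segments and rectangles slightly. In the disjoint union of the $C_j$ we obtain the usual *parallelity bundle*, an $I$-bundle over a compact surface $\Omega$. The surface $\Omega$ has a 0-handle for each segment, a 1-handle for each rectangle and a 2-handle for each prism. Let $\Omega^1\subset\Omega$ be the graph whose vertices are the segments and whose edges are the rectangles.

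Order the edges of $G$ so that each parallel family is an interval, listed in one of its two natural orders. Let $\Phi$ be the greedy maximal forest: it contains every vertex of $G$, and it contains an edge exactly when the endpoints of that edge are not joined by a path of earlier edges. It has $O(t)$ components.

**Lemma 3.** *Only $O(t)$ rectangles have exactly one side in $\Phi$.*

*Proof.* Let $G_0\subset G$ be the union of the sides of the lower rectangles. It omits $O(t)$ edges. Exchanging the sides of each lower rectangle defines an involutive graph automorphism $\iota$ of $G_0$.

Let $\Phi_0$ be the greedy forest of $G_0$ in the induced order. Then $\Phi\cap G_0\subset\Phi_0$. Also $\Phi_0$ has no more edges than $\Phi$, since $\Phi$ is a maximal forest of $G$. Counting edges gives
$$|\Phi_0\setminus\Phi|\le|\Phi\setminus G_0|=O(t).$$

Let $e<e'$ be the sides of a lower rectangle. The pairs exchanged by $\iota$ are disjoint pairs of consecutive edges, so $\iota$ preserves the set of edges of $G_0$ earlier than $e$. If those edges join the endpoints of $e$, they therefore also join the endpoints of $e'$. Thus $e'\in\Phi_0$ implies $e\in\Phi_0$.

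It follows that if $e\notin\Phi$ and $e'\in\Phi$, then $e\in\Phi_0\setminus\Phi$. This happens for $O(t)$ lower rectangles, and in the same way for $O(t)$ upper rectangles.

So, reading all the families in order, we enter $\Phi$ only $O(t)$ times. Within each family we leave $\Phi$ at most once more than we enter it. There are $O(t)$ families, and the lemma follows. ∎

Let $\Psi_0\subset\Omega^1$ consist of all the vertices and of the rectangles with both sides in $\Phi$.

**Lemma 4.** *The graph $\Psi_0$ is a forest with $O(t)$ components.*

*Proof.* The horizontal boundary over the lower part of $\Psi_0$ is a double cover of that part. By Lemma 3, it is obtained from $\Phi$ by deleting $O(t)$ edges and then some isolated vertices. So it is a forest with $O(t)$ components, and so is the graph it covers. The same argument applies to the upper part. ∎

Extend $\Psi_0$ to a maximal forest $\Psi$ of $\Omega^1$. This adds $O(t)$ edges. We now define two dual graphs, both of valence at most eight.

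The graph $G^*\subset\Sigma'$ has a vertex in each disc and an edge across each arc not in $\Phi$. Its complement is a neighbourhood of $\Phi$, so:

**(D1)** The complement of $G^*$ in each component of $\Sigma'$ is an open disc.

The graph $D\subset\Omega$ has a vertex for each prism. It has an edge across each rectangle that lies between two prisms, is not in $\Psi$, and has neither side in $\Phi$. Every point of $\Omega\setminus D$ can be joined to $\Psi$ in $\Omega\setminus D$, so:

**(D2)** No subgraph of $D$ separates a component of $\Omega$.

Write $D^-$ and $D^+$ for the lower and upper parts of $D$. For a subgraph $\Theta$ of either, let $\tilde\Theta$ be the horizontal boundary of the $I$-bundle over $\Theta$. It double covers $\Theta$. We draw the graphs consistently along each family of parallel discs, so that $\tilde\Theta\subset G^*$. Lemmas 3 and 4 give:

**(D3)** Each of $\tilde D^-$ and $\tilde D^+$ contains all but $O(t)$ vertices and edges of $G^*$.

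## 4. Finding the bundle to be moved

Call a prism a *fold* if both its ends lie in thick surfaces, a *thin fold* if both lie in thin surfaces, and *spanning* otherwise. The type is constant on each component of $D$.

**Proposition 5.** *There is a universal constant $c_1$ such that the following holds when $p>c_1t$. There are a connected graph of folds $\Gamma\subset D^-$ with $\chi(\Gamma)=-1$, a graph of folds $\Lambda\subset D^+$, and a surjective graph immersion $\kappa:\tilde\Gamma\to\Lambda$ with these properties.*

1. *Starting at $\tilde\Gamma$ and following fibres away from the bundle over $\Gamma$, one crosses only fibres over the spanning part of $D$, possibly none, before arriving at $\tilde\Lambda$. These paths are disjoint and sweep out products of the components of $\tilde\Gamma$ with intervals. The map $\kappa$ is the arrival map followed by projection to $\Lambda$.*
2. *The edges of $\Gamma$ can be ordered, and a lift $\rho^+\subset\tilde\Gamma$ of each edge $\rho$ chosen, so that any other edge of $\tilde\Gamma$ with image $\kappa(\rho^+)$ lies over an edge later than $\rho$.*

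*Proof.* **Counting.** Let $D_f$ and $D_{tf}$ be the parts of $D^-$ consisting of folds and thin folds. Use (D1) and (D3) to compute the left side of (1) from $\tilde D^-$. The spanning part contributes equally to the thick and thin surfaces, so
$$2\chi(D_f)-2\chi(D_{tf})=2-2p+O(t).$$
By (D3), $D^-$ has $O(t)$ components, and so $\chi(D_{tf})\le O(t)$. Hence
$$\chi(D_f)\le-p+O(t). \tag{2}$$

**Choosing $\Gamma$.** Call a disc *good* if its vertex of $G^*$, and all edges of $G^*$ at that vertex, lie in both $\tilde D^-$ and $\tilde D^+$. All but $O(t)$ discs are good.

Let $d_0$ be an end of a lower fold. Move away from the fold through the parallel discs $d_0,d_1,\dots$, and stop at the first disc $d_k$ that is not followed by a spanning prism. Call $d_0,\dots,d_k$ a *column*. Each of its discs is crossed from some $C_j$ into a later compression body. The column can therefore be recovered from any one of its discs by moving backwards. In particular, distinct columns are disjoint.

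Delete from $D_f$ every fold one of whose two columns contains a disc that is not good. This removes $O(t)$ vertices and $O(t)$ edges. If $c_1$ is large enough, (2) shows that the remaining graph has negative Euler characteristic. It then contains a connected subgraph $\Gamma$ with $\chi(\Gamma)=-1$.

**Following the columns.** Each column starting on $\tilde\Gamma$ ends in a good disc. That disc is followed by a non-spanning prism, which we call the *cap* of the column.

Suppose an edge of $\tilde\Gamma$ joins $d_0$ to $d_0'$. Since these discs are good, the edge also lies over an edge of $D$ on the far side, joining the next prisms of the two columns. Those prisms have the same type. If they are spanning, the other lift of this edge of $D$ is an edge of $G^*$ joining $d_1$ to $d_1'$, and we repeat the argument.

Thus each component of $\tilde\Gamma$ is carried along the columns as a whole, until it arrives at the caps. The caps, with the edges obtained in this way, form a graph $\Lambda\subset D$. We obtain a surjective immersion $\kappa:\tilde\Gamma\to\Lambda$.

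**The caps are upper folds.** If the last disc of a column is thick, its cap is an upper fold. Otherwise the cap is a thin fold in a lower body $C$. We rule out this second case.

In that case, a copy of a component of $\tilde\Gamma$ lies in a component $Y$ of $\tilde D_{tf}$, so $\chi(Y)<0$. Let $\iota$ be the covering involution of $\tilde D_{tf}$. Every cycle $z$ in $Y$ is homologous in $C$ to $\iota z$, and both cycles lie in $G^*\cap\partial_-C$. Both maps
$$H_1(G^*\cap\partial_-C)\to H_1(\partial_-C)\to H_1(C)$$
are injective, the first by (D1). Hence $\iota z=z$. So $\iota$ preserves $Y$ and acts trivially on its homology. Its Lefschetz number is $\chi(Y)\ne0$, although it has no fixed point. This contradiction proves (1) of the proposition.

**The order.** Each edge $\rho$ of $\Gamma$ corresponds to a lower rectangle. Order these rectangles by the order of their sides in $G$, and let $\rho^+$ be the lift that crosses the later side.

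The columns carry $\rho^+$ forwards through one family of parallel arcs, and reach the rectangle $\kappa(\rho^+)$ through its earlier side. Since columns are disjoint, any other edge with the same image reaches this rectangle through its later side. That edge therefore comes from a rectangle still later in the family. This proves (2) of the proposition. ∎

## 5. Lowering the genus

**Proposition 6.** *If $p>c_1t$, then $SP=S^2P'$ for some splitting $P'$ of genus $p-1$.*

*Proof.* Take $\Gamma$, $\Lambda$ and $\kappa$ from Proposition 5, and let $Z$ be the $I$-bundle over the graph $\Gamma$. We will move $N(Z)$ from one handlebody of $P$ to the other.

**Step 1: a convenient amalgamation.** Consider a component of $\Omega$ that meets $\Gamma\cup\Lambda$. By (D2), the graph does not separate it. If the component is closed, remove a disc missing the graph. Then cut along arcs that miss the graph and join distinct boundary circles, until one boundary circle remains. The graph is still non-separating and contains a cycle, so the resulting surface is not a disc.

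The $I$-bundles over these surfaces are a bundle $J\supset Z$ in a lower body, and bundles $J_i$ in upper bodies whose bases contain $\Lambda$.

In each $C_j$, let $W$ be a fibred neighbourhood of the parts of the paths in Proposition 5(1) that cross $C_j$. Its base is a neighbourhood of disjoint copies of components of $\tilde\Gamma$ in $G^*\cap\partial_-C_j$. By (D1), the hypotheses of Lemma 2 hold. Apply that lemma in every $C_j$.

Insert a product collar along $\Sigma$. Choose a Morse function and a gradient-like flow compatible with these decompositions, as follows.

* The flow is vertical on the collar and on the product pieces.
* It exits the handlebody pieces of lower bodies and enters those of upper bodies.
* Each cutting disc contributes one critical point, of index one in a lower body and index two in an upper body.

The paths of Proposition 5(1) are now flow segments from $\hat J$ to the $\hat J_i$. Perturb the flow away from these paths so that no flow line joins two of the critical points just listed, except from index one to index two.

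By (F2), we can describe $P=(A,B)$ using this flow. The handlebody $A$ is the union of the lower handlebody pieces and thin neighbourhoods of the descending arcs of the listed index-one points. Its complement $B$ deformation retracts to the union of the upper handlebody pieces and the ascending arcs of the listed index-two points. The descending arcs miss the paths, since distinct flow lines are disjoint. Thus $Z\subset A$, we have $Z\cap\partial A=\tilde\Gamma$, and the paths lie in $B$.

**Step 2: $B''=B\cup N(Z)$ is a handlebody.** Each $\hat J_i$ deformation retracts to the base of $J_i$. Since $\Lambda$ does not separate this base, the base collapses to a graph containing its part of $\Lambda$. This gives a homotopy equivalence from $B$ to a graph $L\supset\Lambda$. The paths show that, under this equivalence, the inclusion $\tilde\Gamma\to B$ is homotopic to $\kappa$. Hence
$$B''\simeq L\cup_\kappa Z.$$

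This complex has one 2-cell for each edge $\rho$ of $\Gamma$. By Proposition 5(2), once the 2-cells later than $\rho$ have been removed, $\kappa(\rho^+)$ is a free edge of the 2-cell over $\rho$. Collapsing the 2-cells in decreasing order leaves a graph.

So $B''$ is a compact, orientable, aspherical 3-manifold with free fundamental group. It is irreducible by the Poincaré conjecture, and is therefore a handlebody.

**Step 3: comparison with $SP$.** Let $\Gamma_0$ be a maximal tree of $\Gamma$. A fibred neighbourhood of the part of $Z$ over $\Gamma_0$ is a regular neighbourhood of one fibre of $J$. This fibre is boundary parallel in $\hat J$, since the base of $J$ has boundary. It is therefore boundary parallel in $A$. Moving its neighbourhood from $A$ to $B$ gives the splitting $(A',B')=SP$.

The two edges of $\Gamma\setminus\Gamma_0$ give two disjoint properly embedded discs in $A'$. Cutting along them gives
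$$A''=\overline{A\setminus N(Z)}.$$
This is connected, because $\Gamma$ does not separate the base of $J$. Hence $A''$ is a handlebody of genus $p-1$, and $P'=(A'',B'')$ is a Heegaard splitting. Since $A'$ is $A''$ with two 1-handles attached, (F1) gives $SP=S^2P'$. ∎

## 6. A linear bound for the remaining splittings

Let $Q_T$ be the splitting whose second handlebody is $N(T^1)$. The next proposition also follows from [J2]. The forest gives a short independent proof.

**Proposition 7.** *The splittings $P$ and $Q_T$ have a common stabilization of genus at most $3p+O(t)$.*

*Proof.* Let $K\subset T^2$ be the union of $T^1$, the forest $\Phi$, and the rectangles with both sides in $\Phi$. Then $K\cap\Sigma=\Phi$. This complex can be collapsed in two ways.

**(a)** Collapse each maximal block of consecutive rectangles onto its first arc and $T^1$. Thus $K$ collapses to a graph containing $T^1$.

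**(b)** The segments and rectangles of $K$ form an $I$-bundle over the forest $\Psi_0$. Collapse each of its trees from the leaves, keeping the horizontal boundary fixed. One segment remains for each tree. By Lemma 4, $K$ collapses, keeping $\Phi$ fixed, to the union of $\Phi$ and $O(t)$ further edges.

Put $M_j=C_1\cup\dots\cup C_j$. For $X=M_j$ or $X=C_j$, let
$$V(X)=\overline{X\setminus N(\partial X\cup K)}.$$
The faces of $T$ cut $V(X)$ along discs into copies of the components of $X\cap\Delta$, for the tetrahedra $\Delta$. These components are handlebodies, since $\Sigma$ meets $\Delta$ in discs and tubed pairs of discs whose tubes are parallel to edges. So $V(X)$ is a union of handlebodies.

By (b), $V(X)$ is the exterior of a graph in $X$, and so it is connected in each component of $X$. It therefore defines a Heegaard splitting of each component of $X$.

Let $P_j$ be the amalgamation of this splitting of $M_j$ with the trivial splittings of $C_{j+1},\dots,C_n$. Then $P_0=P$. By (a) and (F1), $P_n$ is a stabilization of $Q_T$. A splitting has only one stabilization of each genus, so it suffices to find a common stabilization of $P_{j-1}$ and $P_j$ of genus at most $3p+O(t)$.

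Let $F=C_j\cap M_{j-1}$. The sum $g(F)$ of the genera of its components is at most $p$. Let $E\subset F\setminus K$ consist of one small disc in each component.

Join a thin collar of $F$ in $C_j$ to $V(C_j)$ by vertical 1-handles over $E$. The result is a compression body. Its complement is a regular neighbourhood of the union of $\partial C_j\setminus F$ and a graph, by (b) and because $F\setminus E$ collapses to a graph containing $\Phi\cap F$. So we have a splitting of $C_j$ separating $F$ from the rest of the boundary. By (F1), it is a stabilization of the trivial splitting. Substitute it for the trivial splitting of $C_j$ in the definition of $P_{j-1}$. By (F2), the result $P_j'$ is a stabilization of $P_{j-1}$.

Now form $P_j'$ by amalgamating first along $F$. This gives the splitting of $M_j$ whose handlebody side consists of $V(M_{j-1})$ and $V(C_j)$, joined through $E$. Its other side is the neighbourhood in $M_j$ of
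$$\partial M_j\cup(K\cap M_j)\cup(F\setminus E).$$
This is obtained from the neighbourhood of $\partial M_j\cup(K\cap M_j)$ by attaching 1-handles, and their number is
$$\chi(\Phi\cap F)-\chi(F\setminus E)=2g(F)+O(t).$$
By (F1) and (F2), $P_j'$ is also a stabilization of $P_j$.

The genus of an amalgamation of $M$ is one plus the number of 2-handles minus the number of 3-handles. For $P_j'$, the contribution of $M_j$ to this difference is at most $2g(F)+O(t)$, by (b) and the count above. Each upper body contributes a nonnegative amount to the same difference for $P$, and these amounts sum to $p-1$. So the later bodies contribute at most $p-1$, and $P_j'$ has genus at most $3p+O(t)$. ∎

## 7. Proofs of Theorems A and B

We now drop the assumptions on $M$ and $P$. Both theorems follow from this statement:

> **(∗)** There is a splitting $Q$ of $M$ such that, for every splitting $P$, the splitting $SP$ is a stabilization of a splitting $P_0$ that has a common stabilization with $Q$ of genus $O(t)$.

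**Prime manifolds.** For $S^3$ and $S^2\times S^1$, splittings of each genus are unique [W], and (∗) is immediate. Otherwise $M$ is irreducible, and we take $Q=Q_T$.

Suppose $P$ has genus $p$ and is either stabilized or satisfies $p>c_1t$. Then $SP=S(SP')$ for some $P'$ of genus $p-1$. This is trivial in the first case, and is Proposition 6 when $P$ is unstabilized. By induction on the genus, for every $P$ we have
$$SP=S^kP_0,\qquad k\ge1,$$
with $P_0$ unstabilized of genus at most $c_1t$. Proposition 7, applied to $P_0$, gives (∗).

**Connected sums.** Fix separating spheres that decompose $M$ into prime summands $Y_i$. There are $O(t)$ summands, and they have triangulations with $O(t)$ tetrahedra in total. Indeed, Matveev complexity is at most $t$ and is additive under connected sum. For prime manifolds other than $S^3$, $S^2\times S^1$, $\mathbb{RP}^3$ and $L(3,1)$, it equals the least number of tetrahedra in a possibly singular triangulation [Ma, Chapter 2].

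By the strong Haken theorem [S2], any splitting $P$ can be isotoped to meet each of the fixed spheres in one circle. Thus $P=\#P_i$, where $P_i$ is a splitting of $Y_i$.

The sum along these spheres depends only on the isotopy classes of the ordered splittings $P_i$. To see this, note that $\pi_1$ of a Heegaard surface maps onto $\pi_1(Y_i)$, and $\pi_1SO(2)$ maps onto $\pi_1SO(3)$. Any motion of the summing balls during an isotopy can therefore be undone by moving them along the surface.

A stabilization of $P$ can be placed in any summand. Place it in the first and apply the prime case. Since $k\ge1$ there, at least one stabilization remains, and we move it to the next summand. Continuing, we find that $SP$ is a stabilization of $\#(P_i)_0$. Let $Q$ be the sum of the splittings chosen for the $Y_i$. Adding the bounds for the summands proves (∗).

**Conclusion.** Choose an integer $c$ so that the genus in (∗) is at most $ct$. Let $P$ have genus $p$, and let $g\ge\max\{p+1,ct\}$. The genus-$g$ stabilization of $P$ is a stabilization of $SP$, and hence of $P_0$. It is therefore the genus-$g$ stabilization of $Q$, which does not depend on $P$. This proves Theorem A.

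If $p>ct$, then $P_0$ has genus less than $p$, so $SP=S^kP_0$ with $k\ge2$. Taking $P'=S^{k-2}P_0$ proves Theorem B. ∎
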